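# Finite-time blow-up from small smooth data for the cubic Schrödinger equation on the Heisenberg group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cubic Schrödinger equation on the Heisenberg group $\mathbb H^1$, defocusing or focusing, has solutions that blow up in finite time from $C_c^\infty$ data that are arbitrarily small in any given Sobolev norm. This answers the global regularity question for this energy-critical equation in the negative. Moreover, smooth data with arbitrarily short lifespan are dense among radial functions in $H^k$ for every $k<2$. Local well-posedness is known for $k>2$.

## 1. Introduction

Let $\Delta_{\mathbb H}=\frac14\big((\partial_{x_1}+2x_2\partial_s)^2+(\partial_{x_2}-2x_1\partial_s)^2\big)$, and consider

$$i\partial_tu+\Delta_{\mathbb H}u=\kappa|u|^2u,\qquad \kappa=1\ \text{(defocusing)},\quad \kappa=-1\ \text{(focusing)}.\tag{1}$$

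A function is *radial* if it depends only on $r=x_1^2+x_2^2$ and $s$. Let $H^k$ be the domain of $(-\Delta_{\mathbb H})^{k/2}$, and let $H^\infty=\bigcap_kH^k$.

### Previous results

For $k>2$ one has $H^k\subset L^\infty$ and $\|fh\|_{H^k}\lesssim\|f\|_\infty\|h\|_{H^k}+\|h\|_\infty\|f\|_{H^k}$ [CRT]. Hence each $u_0\in H^\infty$ has a unique maximal $H^\infty$ solution, with lifespan $T_*\gtrsim_k\|u_0\|_{H^k}^{-2}$. It depends continuously on $u_0$ in $H^k$, and it continues as long as it stays bounded.

The linear flow has no dispersion [BGX], and the flow map cannot be smooth on $H^k$ for $k<2$ (see [GG, GL]). Whether smooth solutions are global is posed as an open problem in [GG, G1, G2]; see also [GL]. This question, together with its analogue for the Grushin operator, motivated the introduction of the cubic Szegő equation [GG].

For $\kappa=-1$, Gassot [G1] constructed ground state traveling waves with speeds in $(-1,1)$. For speeds near $1$ she proved their uniqueness, and she constructed weak solutions that stay near their orbit [G2]. Improved local theories are known in related geometries [BL, GL, HO]. Glassey's convexity argument applies only to focusing data of negative energy, which are large in $\dot H^1$.

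To my knowledge, neither blow-up nor global regularity was known for the defocusing equation, or for small data with either sign. The Euclidean counterpart, the defocusing cubic equation on $\mathbb R^4$, is globally regular [RV]. The defocusing blow-up results [MRRS, O] concern energy-supercritical equations.

### New results

Put $\zeta=1+r-is$. For $c\in\mathbb R$, $a\in\mathbb C\setminus\{0\}$ and $\xi\in\mathbb R$, put

$$W_c=|1-c^2|^{1/2}\,\zeta^{-\frac{1+c}2}\,\bar\zeta^{-\frac{1-c}2},\qquad \mathcal T_{a,\xi}f(r,s)=\frac1{\bar a}f\Big(\frac r{|a|^2},\frac{s-\xi}{|a|^2}\Big).\tag{2}$$

These functions appear in Folland and Stein's computation of fundamental solutions [FS]. We check in §3 that $W_c(r,s-ct)$ solves (1) with $\kappa=\operatorname{sgn}(c^2-1)$. So the *defocusing* equation has traveling waves, with speeds $|c|>1$.

Say that $u$ **collapses at time $T_*$** if its lifespan is $T_*<\infty$ and there are $c\neq\pm1$, $a(t)$ and $\xi(t)$ such that, as $t\uparrow T_*$, the difference $u(t)-\mathcal T_{a(t),\xi(t)}W_c$ converges in $\dot H^1$ and

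$$\|u(t)\|_\infty\asymp|a(t)|^{-1}=(T_*-t)^{-1}|\log(T_*-t)|^{O(1)}.$$

**Theorem 1.** *Let $\kappa=\pm1$ and $k>2$. For every sufficiently small $\varepsilon>0$ there is a radial $u_0\in C_c^\infty(\mathbb H^1)$ with $\|u_0\|_{H^k}\le\varepsilon$ whose solution collapses at a time $T_*\le C_k\varepsilon^{-2}$.*

Thus the elementary lower bound on the lifespan is sharp.

**Theorem 2.** *Let $\kappa=\pm1$, $0\le k<2$ and $\varepsilon>0$. The radial $C_c^\infty$ data whose solutions collapse before time $\varepsilon$ are dense in the radial subspace of $H^k$.*

A collapsing solution has no limit in $H^1$ at $T_*$, and its $H^k$ norm tends to infinity for every $k>1$. So for $1\le k<2$, which includes the energy space, the smooth flow does not extend to a local flow on any $H^k$-neighborhood of any radial datum. We do not address the endpoint $k=2$ or the uniqueness of weak solutions.

### Method

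We work in Gassot's regime of speeds near $1$. The parameter $a$, which encodes scale and phase, is the coefficient of the tail of the traveling wave. This tail fails logarithmically to be square integrable. As a result $a$ has a large inertia and moves almost in a straight line in $\mathbb C$. A one-parameter shooting argument aims it at $0$.

This codimension-one picture, and the use of energy estimates above the energy level, are inspired by the work of Merle, Raphaël and Rodnianski on Schrödinger maps [MRR]. In the defocusing case the Hessian of the action has infinitely many directions of each sign. We control the radiation by a local smoothing estimate, whose compactness proof resembles the treatment of Rayleigh's equation in [WZZ].

Besides the local theory above, we quote two results.

* The Sobolev inequalities $\|f\|_{L^4}\lesssim\|\nabla_{\mathbb H}f\|_{L^2}$ and $\|\nabla_{\mathbb H}f\|_{L^4}\lesssim\|\Delta_{\mathbb H}f\|_{L^2}$ [FS].
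* Kato's theorem [K]: if $B$ is self-adjoint, $J$ is bounded and $\sup_{\omega\notin\mathbb R}\|J(B-\omega)^{-1}J^*\|<\infty$, then $\int_{\mathbb R}\|Je^{-i\tau B}h\|^2d\tau\lesssim\|h\|^2$.

## 2. Function spaces

From now on all functions are radial. We regard them as functions of $y=(r,s)\in[0,\infty)\times\mathbb R$, with measure $dy=dr\,ds$. Write

$$A=-\Delta_{\mathbb H}=-\partial_rr\partial_r-r\partial_s^2,\qquad D=-i\partial_s,\qquad \Lambda=r\partial_r+s\partial_s,$$

$$\langle f,h\rangle=\int f\bar h\,dy,\qquad (f,h)=\langle Af,h\rangle=\int r\,\nabla f\cdot\nabla\bar h\,dy,\qquad\|f\|^2=(f,f).$$

The Hilbert space $\mathcal H$ with norm $\|\cdot\|$ is the radial part of $\dot H^1(\mathbb H^1)$. It is also the axisymmetric part of $\dot H^1(\mathbb R^3)$, so Hardy's inequality gives $\int r|y|^{-2}|f|^2\le4\|f\|^2$. Integrating $\partial_r(r/|y|)=|y|^{-1}-r^2|y|^{-3}$ against $|f|^2$ improves this to

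$$\int|y|^{-1}|f|^2\,dy\le8\|f\|^2.\tag{3}$$

Take the Fourier transform in $s$ and expand in Laguerre functions of $r$. With $j$ running over the odd integers and $|j|=2n+1$, this gives

$$f=\sum_j\frac1{\sqrt\pi\,|j|}\int_0^\infty\tilde f_j(E)\,e^{iEs/j}e^{-Er/|j|}\,\mathrm L_n(2Er/|j|)\,dE.\tag{4}$$

The map $f\mapsto\tilde f$ is unitary from $\mathcal H$ onto $L^2(\mathbb R_+;\ell^2)$. In this representation

$$A=E,\qquad D=E/j,\qquad \Lambda=-\partial_EE.$$

Let $\Pi$ be the projection onto the component $j=1$. Write $f_+=\Pi f$ and $f_\perp=f-f_+$.

Put $\check f(x)=(2\pi)^{-1/2}\int_0^\infty e^{iEx}\tilde f(E)\,dE$, and define

$$\|f\|_X=\|\langle x\rangle^{-1}\check f\|_{L^2(\mathbb R;\ell^2)},\qquad X^*=\{f:\tilde f\in H^1(\mathbb R_+;\ell^2)\},\qquad Y=\{f\in X^*:\tilde f(0)=0\}.$$

Up to equivalence of norms, $X^*$ is dual to $X$ under $(\cdot,\cdot)$. Also $\|f\|_Y=\|\langle x\rangle\check f\|_{L^2}$.

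Let $\|f\|_M$ be the sum of $\|f\|_\infty$ and the norm of multiplication by $f$ on $\mathcal H$. Let $S^{-n}$ be the class of symbols satisfying $|\nabla^lf|\le C_l|\zeta|^{-n-l}$ for all $l$.

**Lemma 3.**

(a) $\|f\|_M\lesssim\|f\|_\infty+\||y|\nabla f\|_\infty$, and $\|f\|_M\lesssim\|f\|^{1/2}\|Af\|^{1/2}$.

(b) $\|f\|_{X^*}\lesssim\|f\|+\||y|^{1/2}(\Lambda+1)f\|_{L^2}$, and $\|f\|_Y\lesssim\|\zeta f\|$.

(c) For $h\in\mathcal H$ we have $\|h/\zeta\|\lesssim\|h\|_X$. If also $Ah\in\mathcal H$, then $\|(h-h(0))/\zeta\|\lesssim\|Ah\|$.

*Proof.* (a) The first bound follows from (3). Since $|e^{-x/2}\mathrm L_n(x)|\le1$, formula (4) gives $\|f\|_\infty\lesssim\int|\tilde f|\,dE\lesssim\|f\|^{1/2}\|Af\|^{1/2}$. Moreover

$$\|r^{1/2}h\nabla f\|_{L^2}\lesssim\|h\|_{L^4}\|\nabla_{\mathbb H}f\|_{L^4}\lesssim\|h\|\|Af\|_{L^2},\qquad \|Af\|_{L^2}^2\le\|f\|\|Af\|.$$

(b) We have $\|\partial_E\tilde f\|_{L^2}=\sup_{\|h\|=1}|\langle(\Lambda+1)f,h\rangle|$, so (3) gives the first bound. For the second, write $(\Lambda+1)f=\partial_s(sf)+rf_r$. Using $|D|\le A$, part (a) and (3), we get

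$$|\langle(\Lambda+1)f,h\rangle|\lesssim\big(\|sf\|+\|r^{1/2}|y|f_r\|_{L^2}\big)\|h\|\lesssim\|\zeta f\|\|h\|.$$

Similarly $\|\tilde f/E\|_{L^2}\lesssim\||y|^{1/2}f\|_{L^2}\lesssim\|\zeta f\|$, which forces $\tilde f(0)=0$.

(c) We first show that $\|\zeta^{-1}\Lambda f\|\lesssim\|Af\|$ for $f\in H^\infty$. By (a), $\|\zeta^{-1}sf_s\|\lesssim\|f_s\|\le\|Af\|$. The function $\psi=rf_r$ vanishes at the origin and satisfies $|\nabla\psi|\le|Af|+r|\nabla f_s|$. Hardy's inequality on rays and (3) give

$$\|\psi/\zeta\|^2\lesssim\int r\Big(\frac{|\nabla\psi|^2}{|y|^2}+\frac{|\psi|^2}{|y|^4}\Big)\lesssim\int r\frac{|\nabla\psi|^2}{|y|^2}\lesssim\|Af\|^2.$$

By density, assume that $\tilde h$ has compact support in $(0,\infty)$. Define $f$ by $\check f=\check h/(1-ix)$. Then $\|f\|=\|h\|_X$ and $h=f-\Lambda A^{-1}f$, which proves the first claim. The second follows from

$$h-h(0)=\int_0^1\Lambda[h(\rho\,\cdot)]\,\frac{d\rho}\rho,\qquad \|A[h(\rho\,\cdot)]\|=\rho^{1/2}\|Ah\|.\qquad∎$$

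In particular $S^0\subset M$, $S^{-1}\subset\mathcal H$ and $S^{-2}\subset Y$. For $V\in S^{-2}$,

$$\|Vh\|_Y+\|V\bar h\|_Y\lesssim\|h/\zeta\|\lesssim\|h\|_X,\qquad\int|Vhf|\,dy\lesssim\|h/\zeta\|\,\|f\|.\tag{5}$$

## 3. Traveling waves and their linearization

Fix a small $\delta\ne0$ of sign $-\kappa$, and consider

$$iU_\tau=A_\delta U-|U|^2U,\qquad A_\delta=D+\delta^{-1}(A-D).\tag{6}$$

Solutions of (6) correspond to solutions of (1) through

$$u=\begin{cases}|\delta|^{1/2}\,U(|\delta|t,\,r,\,s-(1-\delta)t),&\kappa=-1,\\ |\delta|^{1/2}\,\bar U(|\delta|t,\,r,\,(1-\delta)t-s),&\kappa=1.\end{cases}\tag{7}$$

**All implicit constants below are independent of $\delta$.** The operators $\mathcal T_{a,\xi}$ are unitary on $\mathcal H$ and commute with $\Pi$. The map $U\mapsto\mathcal T_{a,\xi}U(\tau/|a|^2)$ preserves (6).

For small $\gamma\in\mathbb R$, the operator $A_\delta-\gamma D$ acts on the $j$-th component as $\nu_jE$, where

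$$\nu_1=1-\gamma,\qquad|\nu_j|\ge\frac1{2|\delta|}\quad(j\neq1).$$

In the variables $\zeta,\bar\zeta$ we have $A-cD=-4r\partial_\zeta\partial_{\bar\zeta}-(1-c)\partial_\zeta-(1+c)\partial_{\bar\zeta}$. Since $\zeta+\bar\zeta=2+2r$, it follows that

$$(A-cD)W_c=(1-c^2)|\zeta|^{-2}W_c.$$

This proves the assertion after (2). Now put $\delta'=\delta(1-\gamma)$ and

$$\Gamma_\gamma(r,s)=\sqrt{(1-\gamma)(2-\delta')}\,(r-is)^{-1+\delta'/2}(r+is)^{-\delta'/2}.$$

Taking $c=1-\delta'$, we see that

$$Q=Q_{a,\xi,\gamma}:=a\,\Gamma_\gamma(r+|a|^2,s-\xi)=\mathcal T_{a,\xi}Q_{1,0,\gamma}\quad\text{solves}\quad(A_\delta-\gamma D)Q=|Q|^2Q.\tag{8}$$

For $\alpha\in\mathbb C$, let $Z[\alpha]$ be the real-linear derivative of $Q$ with respect to $a$ in the direction $\alpha$. Define

$$V_fh=2|f|^2h+f^2\bar h,\qquad L=A_\delta-\gamma D-V_Q.$$

The operator $L$ is symmetric for $\operatorname{Re}\langle\cdot,\cdot\rangle$, and $LZ[\alpha]=LQ_s=0$.

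The function $\Gamma_\gamma$ is homogeneous of degree $-1$. Hence, near $(a,\xi,\gamma,\delta)=(1,0,0,0)$ and for $|\alpha|\le1$,

$$(\Lambda+1)Q,\quad Z[\alpha]-\alpha Q_{1,0,\gamma},\quad\partial_a^2Q,\quad Q_s,\quad\partial_sZ[\alpha]\quad\text{lie in }S^{-2},\tag{9}$$

with smooth dependence on the parameters. By Lemma 3(b), $Q$ and $Z[\alpha]$ depend smoothly on the parameters in $S^{-1}\cap X^*$. At $(1,0,0,0)$, $Q$ is Gassot's profile $Q_+=\sqrt2/\zeta$, and we write $Z_+$ for $Z$.

### The limiting operator

The space $\mathcal H_+=\Pi\mathcal H$ is the Hardy space in the variable $z=s+ir$. On it, $h(0,s)=\sqrt2\,\check h(s)$ and $\|h\|_X=\|h/\zeta\|$. Put $\varpi=1-2/\zeta=(z-i)/(z+i)$. An orthonormal basis is

$$e_n=\sqrt{2/\pi}\,\zeta^{-1}\varpi^n,\qquad\tilde e_n=\sqrt2\,e^{-E}\mathrm L_n(2E)\qquad(n\ge0).$$

Write $h=\sum h_ne_n$. The coefficients $h_n$ extend continuously to $X_+=\zeta\mathcal H_+$, which is the completion of $\mathcal H_+$ in the norm of $X$. This space contains the constant function $1$, all of whose coefficients equal $\sqrt{2\pi}$.

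With $h_{-1}=0$, the Laguerre recurrence and the identity $\zeta^{-1}=(1-\varpi)/2$ give

$$(Dh)_n=\tfrac12\big[(2n+1)h_n-(n+1)h_{n+1}-nh_{n-1}\big],\qquad\|h\|_X^2=\tfrac14\sum_{n\ge0}|h_n-h_{n-1}|^2.\tag{10}$$

Define $Ke_n=e_n/(n+1)$ and $m=1-2K$, so that $me_n=\frac{n-1}{n+1}e_n$. Let $P$ be the projection onto the modes $n\ge2$. The discrete Hardy inequality gives $\|Kh\|\lesssim\|h\|_X$. Hence $P$, $m$ and $m^{-1}P$ are bounded on both $\mathcal H_+$ and $X_+$.

Differentiating $e_n$, and using Laguerre's equation, we find

$$DKh=\frac{2h}{1+z^2}-\frac{Kh}{1+iz},\qquad E\,\partial_E\widetilde{Kh}(E)=\int_0^E\big((t+1)\widetilde{Kh}(t)-2\tilde h(t)\big)dt.\tag{11}$$

Both identities extend to all $h\in\mathcal H_+$ by density.

The measure $4|\zeta|^{-4}dy$ is area measure on the disc $|\varpi|<1$. Therefore

$$\langle|Q_+|^2e_n,e_l\rangle=\frac{\delta_{nl}}{n+1},\qquad\langle Q_+^2\bar e_n,e_l\rangle=\delta_{n0}\delta_{l0}.$$

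It follows that, on $\mathcal H_+$ and by continuity on $X_+$,

$$\Pi(|Q_+|^2h)=DKh,\qquad\mathcal Lh:=Dh-\Pi V_{Q_+}h=D(mh-\bar h_0e_0).\tag{12}$$

This diagonalizes the Hessian studied in [G1]. Direct calculation also gives

$$Q_+=\sqrt\pi e_0,\qquad Z_+[\alpha]=\sqrt\pi(i\operatorname{Im}\alpha\;e_0+\operatorname{Re}\alpha\;e_1),\qquad\partial_sQ_+=\tfrac{i\sqrt\pi}2(e_0-e_1).$$

By the mean value property, there is a real-linear map $\ell$, *given by integration against $C_c^\infty$ functions*, such that $\ell(h)=(\operatorname{Im}h_0,h_1)\in\mathbb R\times\mathbb C$ for all holomorphic $h$. The formulas above show that

$$\mathbb C\times\mathbb R\ni(\alpha',\gamma')\longmapsto\ell(Z_+[\alpha']-\gamma'\partial_sQ_+)\quad\text{is invertible.}\tag{13}$$

**Lemma 4.** *Let $(a,\xi)=(1,0)$ and let $|\delta|+|\gamma|$ be small. If $g,Ag\in\mathcal H$ and $\ell(g)=0$, then $\|Ag\|+\|g/\zeta\|\lesssim\|Lg\|$.*

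*Proof.* Put $\theta=|\delta|+|\gamma|$ and $I=\|Lg\|+\|g/\zeta\|$. From $(A_\delta-\gamma D)g=Lg+V_Qg$ and (5), we get $\|Ag_+\|\lesssim I$ and $\|Ag_\perp\|\lesssim\theta I$.

Let $h=g_++g_\perp(0)\in X_+$. By Lemma 3(c), $\|(g-h)/\zeta\|\lesssim\theta I$. Hence

$$|\ell(h)|\lesssim\theta I,\qquad\|\mathcal Lh\|\lesssim\|Lg\|+\theta I.$$

The function $p=mh-\bar h_0e_0$ is a constant plus an element of $\mathcal H_+$, and $Dp=\mathcal Lh$. So Lemma 3(c) gives $\|p-p(0)\|_X\lesssim\|\mathcal Lh\|$. Since $p_1=0$, while the constant function has nonzero coefficients, we conclude that $\|p\|_X\lesssim\|\mathcal Lh\|$.

Finally, $Ph=m^{-1}Pp$ and $\operatorname{Re}h_0=-p_0/2$, so $\|h\|_X\lesssim\|p\|_X+|\ell(h)|$. Thus $I\lesssim\|Lg\|+\theta I$, and the last term can be absorbed. ∎

## 4. Local smoothing

Time norms are taken over an interval $[0,T]$, with constants independent of $T$. For a scalar function $\lambda\in L^2(0,T)$, extended by zero, put

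$$[\lambda]=\|\mu\hat\lambda\|_{L^2(\mathbb R)},\qquad\mu(\omega)=\log(2+1/|\omega|).$$

For $\omega\notin\mathbb R$, let $\psi_\omega$ be the boundary value on $r=0$ of $(D-\omega)^{-1}\zeta^{-1}$. Then

$$|\psi_\omega(s)-\mu(\omega)|\lesssim\log(2+|s|).\tag{14}$$

To see this, let $\operatorname{Im}\omega>0$. Then $\psi_\omega(s)=\int_0^\infty e^{i\omega t}(t-s-i)^{-1}dt$, so

$$|\psi_\omega(s)-\psi_\omega(0)|\le\int_0^\infty\frac{|s|\,dt}{\langle t-s\rangle\langle t\rangle}\lesssim\log(2+|s|).$$

Splitting the integral at $t=1/|\omega|$, and integrating by parts beyond that point, gives $\psi_\omega(0)=\mu(\omega)+O(1)$. The lower half-plane follows from $\psi_{\bar\omega}(s)=\overline{\psi_\omega(-s)}$.

By Plancherel's theorem, for $0\le\tau\le T$ and $T\ge2$,

$$\Big|\int_0^\tau\lambda\Big|\lesssim[\lambda]\Big(\int\frac{\min(T,|\omega|^{-1})^2}{\mu(\omega)^2}d\omega\Big)^{1/2}\lesssim\frac{T^{1/2}}{\log T}[\lambda].\tag{15}$$

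This logarithmic gain will make the motion of $a$ nearly straight.

**Lemma 5.** *For $j$ in some set of indices, suppose that*

$$i\partial_\tau\tilde h_j=\nu_jE\tilde h_j+\lambda(\tau)q_je^{-E}+\tilde F_j+\tilde G_j,$$

*where the $\nu_j$ are real, $|\nu_j|\ge\nu\ge\frac12$, and $|q|_{\ell^2}\lesssim1$. Put $I=\|h(0)\|+\|F\|_{L^2Y}+\|G\|_{L^1\mathcal H}$. Then:*

(i) $\|h(\tau)\|\le\|h(0)\|+\|G\|_{L^1\mathcal H}+C\nu^{-1/2}(\|F\|_{L^2Y}+\|\lambda\|_{L^2})$.

(ii) $\|h\|_{L^2X}\lesssim\nu^{-1/2}(I+[\lambda])$.

(iii) *If there is only one index, with $|\nu_j|\le2$ and $|q_j|\gtrsim1$, then* $[\lambda]\lesssim\|h\|_{L^2X}+I+\|\lambda\|_{L^2}$.

*Proof.* The free flow translates $\check h_j$ at speed $\nu_j$. So free solutions satisfy $\|h\|_{L^2(\mathbb R;X)}^2\le\pi\nu^{-1}\|h(0)\|^2$. Duality gives (i), and Minkowski's inequality handles $G$ in (ii).

Integrating along characteristics, the contribution of $F_j$ to $\check h_j$ is bounded in $L^\infty_xL^2_\tau$ by $\nu^{-1}\|\check F_j\|_{L^1_xL^2_\tau}$. Its total contribution to (ii) is therefore $O(\nu^{-1}\|F\|_{L^2Y})$.

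Continue the contribution of $\lambda$ freely past time $T$. Its Fourier transform in time is a constant multiple of $\nu_j^{-1}q_j\,\psi_{(\omega+i0)/\nu_j}(x)\,\hat\lambda(\omega)$. Now (ii) follows from (14) and the bound $\mu(\omega/\nu_j)\lesssim\mu(\omega)\log(2+|\nu_j|)$.

For (iii), use the lower bound $\mu(\omega)\lesssim1+\|\psi_\omega\|_X$ from (14). The times $\tau>T$ contribute only $O(\|\lambda\|_{L^2})$, by (i) and the free estimate. ∎

By (10) and (12), $P\mathcal L=BP$, where $B=PDm$ acts on $P\mathcal H_+$.

**Proposition 6.** *If $h(\tau)\in P\mathcal H_+$ solves $ih_\tau=\nu Bh+P(F+G)$ with $\frac12\le\nu\le2$, then*

$$\|h\|_{L^2X}\lesssim\|h(0)\|+\|F\|_{L^2X^*}+\|G\|_{L^1\mathcal H}.$$

*Proof.* On $P\mathcal H_+$, the operator $PDP$ is self-adjoint and nonnegative, and $\frac13\le m\le1$. So $B$ is self-adjoint and nonnegative for the equivalent inner product $(m\,\cdot,\cdot)$. It suffices to prove that

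$$\|(B-\omega)^{-1}Pf\|_X\lesssim\|f\|_{X^*}\qquad(\omega\notin\mathbb R,\ f\in\mathcal H_+\cap X^*).\tag{16}$$

Indeed, Plancherel's theorem then handles $F$. The adjoint of $h\mapsto h/\zeta$ for the new inner product maps $\mathcal H_+$ boundedly into $X^*$, because $m^{-1}P$ is bounded on $X_+$. So Kato's theorem handles $h(0)$, and Minkowski's inequality handles $G$.

Since $Pe_0=0$ and $\tilde e_0(0)\neq0$, we may take $f\in Y$ in (16). Suppose that (16) fails. Then there are sequences $h,f,\omega$, whose index we suppress, with

$$(B-\omega)h=Pf,\qquad\|h\|_X=1,\qquad\|f\|_Y\to0.$$

We pass to subsequences freely. We may assume that $\operatorname{Im}\omega$ has a fixed sign and that $\omega\to\omega_*\in\mathbb C\cup\{\infty\}$. By (10),

$$(Dm-\omega)h=f+\lambda_0e_0+\lambda_1e_1,\qquad\lambda_0=-f_0,\quad\lambda_1=-f_1-h_2/3.\tag{17}$$

By (11), on the line $r=0$ this reads

$$(D-\omega)h=Vh+f^\flat+\lambda\zeta^{-1},\tag{18}$$

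where

$$V=\frac4{1+s^2},\qquad f^\flat=f-\frac{2Kh}{1+is}+\lambda_1(e_1-e_0),\qquad\lambda=\sqrt{2/\pi}\,(\lambda_0+\lambda_1).$$

The operator $(D-\omega)^{-1}$ maps $L^1(\mathbb R)$ to $L^\infty(\mathbb R)$ with norm at most $1$. So does $(D-\omega-V)^{-1}$, which is conjugate to it by a unimodular function. Since $Vh$ and $f^\flat$ are bounded in $L^1$, the sequence $h-\lambda\psi_\omega$ is bounded in $L^\infty$. Then (14) shows that *$\lambda\mu(\omega)$ is bounded*.

*Step 1: every coefficient $h_n$ tends to $0$.* There are four cases.

If $\omega_*=\infty$, the claim follows from the $n$-th coefficient of (17).

If $\omega_*\in\mathbb C\setminus[0,\infty)$, then $\|h\|\to0$ by self-adjointness.

If $\omega_*=0$, then $\lambda\to0$, so $h_2\to0$. The recurrence given by (10) and (17) yields $h_n\to0$ for all $n$.

Finally let $\omega_*>0$. Pairing (17) with $mh$ gives $|\operatorname{Im}\omega|\,\|h\|^2\to0$. Put $h'=h+\lambda_1e_1/\omega$ and $\varphi=\widetilde{Kh'}$. Since $me_1=0$,

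$$(E-\omega)\tilde h'=\Phi:=2E\varphi+\tilde f+\lambda_0\tilde e_0.$$

Here $\varphi$ is bounded in $L^2$, and $\Phi$ is bounded in $H^1(\mathbb R_+)$ by (5) and (12). So $\varphi\rightharpoonup\varphi_*$, and $\Phi\to\Phi_*=2E\varphi_*$ locally uniformly, with a uniform $C^{1/2}$ bound. We obtain

$$\pi|\Phi_*(\omega_*)|^2=\lim\int_0^\infty\frac{|\operatorname{Im}\omega|\,|\Phi|^2}{|E-\omega|^2}dE=\lim|\operatorname{Im}\omega|\,\|h'\|^2=0.$$

Writing $\Phi=(\Phi-\Phi(\operatorname{Re}\omega))+\Phi(\operatorname{Re}\omega)$, we see that $\tilde h'$ converges in distributions to the locally integrable function $\Phi_*/(E-\omega_*)$. The convergence is uniform near $E=0$. Passing to the limit in (11) gives

$$E\varphi_*'(E)=\int_0^E\Big(t+1+\frac{4t}{\omega_*-t}\Big)\varphi_*(t)\,dt,\qquad\varphi_*(\omega_*)=0.$$

Thus $\varphi_*\in C^1(0,\infty)$, and $\varphi_*'=O(E^{-1/2})$ near $0$. Integration by parts yields

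$$\int_0^{\omega_*}\Big[E|\varphi_*'|^2+\Big(E+1+\frac{4E}{\omega_*-E}\Big)|\varphi_*|^2\Big]dE=0.$$

So $\varphi_*=0$ on $(0,\omega_*]$. For $E>\omega_*$ we have $|\varphi_*(E)|\le(E-\omega_*)\sup_{[\omega_*,E]}|\varphi_*'|$, and Gronwall's lemma gives $\varphi_*\equiv0$. This proves the claim.

*Step 2: contradiction.* By Step 1, $h\rightharpoonup0$ in $X_+$ and $\lambda_0,\lambda_1\to0$. The boundary values of $Kh$ are bounded in $H^1(\mathbb R)$ and tend weakly to $0$, so they tend to $0$ locally uniformly. Hence $f^\flat\to0$ in $L^1$.

By (18), $h-\lambda\psi_\omega=(D-\omega-V)^{-1}(f^\flat+\lambda V\psi_\omega)$. Together with (14), this gives

$$h=\lambda\mu(\omega)\big[1+(D-\omega-V)^{-1}V\big]+o(1)\quad\text{in }\langle s\rangle L^2(\mathbb R).$$

If $\omega_*\ne0$, then $\lambda\mu(\omega)\to0$. If $\omega_*=0$, the bracket converges pointwise and boundedly. In either case a subsequence of $h$ converges strongly in $X_+$. This contradicts $h\rightharpoonup0$ and $\|h\|_X=1$. ∎

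## 5. One step of the collapse

Let $U$ be an $H^\infty$ solution of (6). Given parameters $(a,\xi,\alpha,\gamma)$, put

$$g=U-Q_{a,\xi,\gamma},\qquad v=U_\tau+\gamma U_s,\qquad w=v-Z[\alpha].\tag{19}$$

We impose six real conditions on these six real parameters:

$$\ell(\mathcal T_{a,\xi}^{-1}g)=0,\qquad\ell(\Pi\mathcal T_{a,\xi}^{-1}w)=0.\tag{20}$$

At $(a,\xi)=(1,0)$, the Jacobian of (20) is uniformly invertible when $|\delta|$, $|\gamma|$, $|\alpha|$, $\|g\|_\infty$, $\|Ag\|$ and $\|w\|$ are small. Indeed, the $(a,\xi)$-derivative of the first condition and the $(\alpha,\gamma)$-derivative of the second are both close to minus the map (13). The $(a,\xi)$-derivative of the second condition is $O(|\alpha|+\|w\|)$, and the remaining block is bounded.

Call $U$ *modulated* on a compact time interval if (20) has a continuous solution there, with invertible Jacobian and $\alpha\ne0$. By the implicit function theorem, the parameters are smooth in $\tau$ and are determined by their initial values. They persist, and vary continuously, under small $H^4$ perturbations of the data.

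Put $b=|a\alpha|$, and let $\phi$ be a continuous argument of $-\alpha/a$. Put $w_n=(w,\mathcal T_{a,\xi}e_n)$, so that $w_0$ is real and $w_1=0$. Define

$$\mathcal N^2=|w_0|^2+|w_1|^2+\sum_{n\ge2}\frac{n-1}{n+1}|w_n|^2+\|w_\perp\|^2.$$

Then $\frac13\|w\|^2\le\mathcal N^2\le\|w\|^2$.

We choose a small absolute constant $\eta>0$, and then a much smaller $\theta>0$ depending on $\eta$. In this section, implicit constants depend on neither. Call $U$ **trapped** at a given time if

$$|\delta|+|\gamma|+b^{1/2}<\theta,\tag{21}$$

$$\mathcal N\le\eta^{-1}|a|^{-2}b^{3/2},\qquad\|g\|_M\le|a|^{-1}b^{0.7},\qquad\|g\|\le b^{-0.1}.\tag{22}$$

These conditions, as well as $b$ and $\phi$, are invariant under the symmetries $\mathcal T$. Finally, put $g^\sharp(\tau,r,s)=g(\tau,r,s+\int_0^\tau\gamma)$.

**Proposition 7.** *Suppose that $U$ is trapped at time $\tau_0$, with values $a_0,\alpha_0,\gamma_0,\phi_0,b$. Then $U$ exists and is modulated up to time $\tau_1=\tau_0+\eta|a_0/\alpha_0|$. On $[\tau_0,\tau_1]$ we have $\|U\|_\infty\asymp|a|^{-1}$ and*

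$$\Big|\frac\alpha{\alpha_0}-1\Big|+\Big|\frac{\dot a}{\alpha_0}-1\Big|\le\frac{C_\eta}{|\log b|}\le\eta^2,\qquad|\gamma-\gamma_0|\le C_\eta b,\qquad\|g^\sharp(\tau)-g^\sharp(\tau_0)\|\lesssim b^{1/2}.\tag{23}$$

*Consequently, with $t=(\tau-\tau_0)|\alpha_0/a_0|\in[0,\eta]$,*

$$|a/a_0|=1-t\cos\phi_0+O(\eta^2),\qquad\phi=\phi_0+t\sin\phi_0+O(\eta^2).\tag{24}$$

*If $|\phi_0|\le1$, then $U$ is trapped at $\tau_1$, and (22) holds there with its right sides multiplied by $1-\eta/40$.*

*Proof.* By symmetry, assume that $\tau_0=0$, $a_0=1$ and $\xi(0)=0$. Then $|\alpha_0|=b$. Put

$$T=\eta/b,\qquad R=\eta^{-1}b^{3/2},\qquad\beta=\gamma-\gamma_0.$$

We work in the frame moving at speed $\gamma_0$ in $s$. This replaces $A_\delta$ in (6) by $A_*=A_\delta-\gamma_0D$. It replaces $\xi$ by $\xi-\gamma_0\tau$, which we still call $\xi$. Now $v=U_\tau+\beta U_s$ and $L=A_*-\beta D-V_Q$.

Assume that on an interval $[0,T']\subset[0,T]$ the solution is modulated and satisfies

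$$\begin{gathered}|a-1|+|\xi|\le\eta^{1/4},\qquad|\alpha-\alpha_0|\le b/2,\qquad|\beta|\le b^{0.9},\\ \|w\|\le b^{1.4},\qquad\|g\|_M\le2b^{0.7},\qquad\|g\|\le2b^{-0.1}.\end{gathered}\tag{25}$$

These bounds hold strictly at $\tau=0$, and we shall improve all of them. Time norms are over $[0,T']$.

*Step 1: fixed-time estimates.* By (6) and (8),

$$iv=Lg-V_gQ-|g|^2g.\tag{26}$$

We have $\|v\|\lesssim b$, $\|V_gQ\|\lesssim\|g\|_M\|g/\zeta\|$ and $\||g|^2g\|\lesssim b^{1.3}$. Lemma 4, applied to $\mathcal T_{a,\xi}^{-1}g$, gives

$$\|Ag\|+\|g/\zeta\|\lesssim b.\tag{27}$$

In particular, the Jacobian of (20) stays uniformly invertible.

Next, pair (26) with $Q_s$. We have $LQ_s=0$. Also $\operatorname{Re}\langle Z[\alpha],DQ\rangle=0$, because $\langle DQ,Q\rangle$ does not depend on $a$. Hence

$$|\operatorname{Re}\langle w,DQ\rangle|\lesssim\int\frac{|g|^2}{|\zeta|^3}+\int\frac{|g|^3}{|\zeta|^2}.$$

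The first integral is $O(b^2)$ by (3) and (27). Splitting the second at $|y|=b^{-2}$ bounds it by $C\|g\|_\infty^3|\log b|+Cb^2\|g\|_\infty\|g\|^2\lesssim b^2$.

Put $Q^0=\mathcal T_{a,\xi}Q_+$, and let $Z^0$ be its derivative in $a$. The operator $A^{-1}D$ is bounded on $X^*$ and fixes $Q^0$. Also $\|Q-Q^0\|_{X^*}\lesssim\theta$. Since $\langle w,DQ\rangle=(w,A^{-1}DQ)$, we obtain

$$|w_0|\lesssim b^2+\theta\|w\|_X.\tag{28}$$

*Step 2: evolution equations.* Both $U_\tau$ and $U_s$ solve the linearized equation, so $iv_\tau=(A_*-V_U)v+i\dot\gamma U_s$. Using $LZ[\alpha]=0$, we find

$$g_\tau+\beta g_s=w-Z[\dot a-\alpha]+(\dot\xi-\beta)Q_s-\dot\gamma\,\partial_\gamma Q,\tag{29}$$

$$iw_\tau=(A_*-V_Q)w-iZ[\dot\alpha]+i\dot\gamma Q_s+F+G,\tag{30}$$

where

$$\begin{aligned}F&=-i\partial_a^2Q[\alpha,\dot a]+i(\dot\xi-\beta)\partial_sZ[\alpha]-(V_U-V_Q-V_g)Z[\alpha],\\ G&=i\dot\gamma\,(g_s-\partial_\gamma Z[\alpha])-V_gZ[\alpha]-(V_U-V_Q)w.\end{aligned}$$

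The operator $V_U-V_Q-V_g$ is bilinear in $(Q,g)$. Put $d=|\dot a-\alpha|+|\dot\xi-\beta|$. Lemma 3, together with (9), (25) and (27), gives

$$\|F\|_Y\lesssim b^2+bd,\qquad\|G\|\lesssim b|\dot\gamma|+b^{2.7}+b^{0.7}\|w\|_X+b^{1.4}\|w\|.$$

Differentiate (20), moving the derivatives of $\mathcal T_{a,\xi}^{-1}$ onto the test functions. This gives

$$|\ell(\mathcal T_{a,\xi}^{-1}(g_\tau+\beta g_s))|+|\ell(\Pi\mathcal T_{a,\xi}^{-1}(w_\tau+\beta w_s))|\lesssim(b+d)(\|g/\zeta\|+\|w\|)\lesssim b(b+d).$$

Insert (29) and (30). The terms $w$ and $Lw$ contribute $O(\|w\|_X)$, because $\Pi A_\delta=D\Pi$ and $De_n\in X^*$. By (13),

$$d\lesssim\|w\|_X+|\dot\gamma|+b^2,\qquad|\dot\alpha|+|\dot\gamma|\lesssim\|w\|_X+b^2+bd.$$

Therefore

$$d+|\dot\alpha|+|\dot\gamma|\lesssim\|w\|_X+b^2,\qquad\|F\|_Y\lesssim b^2,\qquad\|G\|\lesssim b^{0.7}(\|w\|_X+b^2).\tag{31}$$

*Step 3: local smoothing.* Put $\Sigma=\|w\|_{L^2X}+R$. Then

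$$\|b^2\|_{L^2}\le\eta^{3/2}R,\qquad\|G\|_{L^1\mathcal H}\lesssim b^{0.2}\Sigma.$$

Apply $\Pi$ to (30), and put $\nu=1-\gamma_0$. By (5), (31) and the smooth dependence of $Q$ on $(\gamma,\delta)$,

$$\begin{gathered}i\partial_\tau w_+=\nu(D-\Pi V_{Q^0})w_+-iZ^0[\dot\alpha]+i\dot\gamma Q^0_s+F^0+\Pi G,\\ \|F^0\|_{X^*}\lesssim\theta\|w\|_X+\|w_\perp\|_X+b^2.\end{gathered}\tag{32}$$

Replacing $(Q^0,Z^0)$ by $(Q_+,Z_+)$ in (32) changes $F^0$ by $O(\eta^{1/4})(\|w\|_X+b^2)$ in $X^*$. The projection $P$ then annihilates $Z_+[\dot\alpha]$ and $\partial_sQ_+$, so Proposition 6 applies to $Pw_+$.

For $n=0,1$ we have $\|\mathcal T_{a,\xi}e_n-e_n\|_{X^*}\lesssim\eta^{1/4}$. So (20) and (28) give $\|(1-P)w_+\|\lesssim\eta^{1/4}\|w\|_X+b^2$. Altogether,

$$\|w_+\|_{L^2X}\lesssim R+(\eta^{1/4}+b^{0.2})\Sigma+\|w_\perp\|_{L^2X}.$$

Next let $q=\tilde Q_{1,0,\gamma_0}(0)\in\ell^2$. Since $Q_{1,0,\gamma_0}$ is close to $Q_+$ in $X^*$, we have $|q|\lesssim1$ and $|q_1|\gtrsim1$. By (9), $Z[\dot\alpha]$ is the sum of three terms:

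* the function with transform $\dot\alpha\,qe^{-E}$;
* a term of size $O(|\dot\alpha|)$ in $Y$;
* the term $\dot\alpha(Q_{1,0,\gamma}-Q_{1,0,\gamma_0})$, of size $O(b^{0.9}|\dot\alpha|)$ in $\mathcal H$.

So (30) has the form required in Lemma 5, with $\lambda=-i\dot\alpha$. The other forcing terms are $O(\Sigma)$ in $L^2Y$ and $O(b^{0.2}\Sigma)$ in $L^1\mathcal H$.

Part (iii) for $j=1$ gives $[\dot\alpha]\lesssim\Sigma$. Part (ii) for $j\neq1$ then gives $\|w_\perp\|_{L^2X}\lesssim|\delta|^{1/2}\Sigma$. Absorbing the small terms, and using part (i), we conclude that

$$\Sigma+[\dot\alpha]\lesssim R,\qquad\|w_\perp\|_{L^2X}\lesssim\theta^{1/2}R,\qquad\|w_\perp(\tau)\|\le\|w_\perp(0)\|+C(\theta^{1/2}+b^{0.2})R.\tag{33}$$

*Step 4: an energy estimate with constant close to one.* By (12),

$$\mathcal E:=\operatorname{Re}\langle(D-V_{Q^0})w_+,w_+\rangle=\mathcal N^2-3w_0^2-\|w_\perp\|^2.$$

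Differentiate $\mathcal E$ using (32). The first term on the right of (32) contributes zero by skew-symmetry. The next two contribute zero because $Z^0[\dot\alpha]$ and $Q_s^0$ lie in the kernel of $D-\Pi V_{Q^0}$. Moreover $\partial_\tau Q^0=O(b^{0.9})$ in $S^{-1}$. So (5) gives

$$|\dot{\mathcal E}|\lesssim b^{0.9}\|w\|_X\|w\|+\|w\|_X\|F^0\|_{X^*}+\|w\|\|G\|.$$

Integrating in time and using (33),

$$|\mathcal E(\tau)-\mathcal E(0)|\lesssim(\theta^{1/2}+\eta^{3/2})R^2+b^{0.2}R\sup\mathcal N.$$

Combine this with (28), (33) and $\mathcal N(0)\le R$. Since $b<\theta^2$ and $\theta$ is small in terms of $\eta$,

$$\sup\mathcal N\le(1+C\eta^{3/2})R.\tag{34}$$

*Step 5: closing the argument.* By (15), (31), (33) and (34),

$$|\alpha-\alpha_0|\lesssim\frac{T^{1/2}R}{\log T}\lesssim\frac{\eta^{-1/2}b}{|\log b|},\qquad d\lesssim R,\qquad|\beta|\lesssim T^{1/2}R=\eta^{-1/2}b.$$

It follows that $|a-1|\le2\eta$ and

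$$|\xi|\le T\sup|\beta|+T^{1/2}\|d\|_{L^2}\lesssim\eta^{1/2}.$$

By (29), $\|\partial_\tau g^\sharp\|\lesssim R$. Hence $\|g^\sharp(\tau)-g(0)\|\lesssim TR=b^{1/2}$. Lemma 3(a) and (27) then give $\|g^\sharp(\tau)-g(0)\|_M\lesssim b^{3/4}$. Both norms are invariant under translation in $s$, so

$$\|g\|_M\le b^{0.7}+Cb^{3/4},\qquad\|g\|\le b^{-0.1}+Cb^{1/2}.\tag{35}$$

All the bounds in (25) are now strictly improved. The solution stays bounded and the Jacobian stays invertible, so a continuity argument reaches $T'=T$. We have proved (23) and $\|U\|_\infty\asymp|a|^{-1}$. Formula (24) follows from $a=1-te^{i\phi_0}+O(\eta^2)$.

Finally, suppose that $|\phi_0|\le1$. Since $\cos1>\frac12$, we have $|a(T)|\le1-\eta/2$. The right sides of (22) are

$$\eta^{-1}|a|^{-1/2}|\alpha|^{3/2},\qquad|a|^{-0.3}|\alpha|^{0.7},\qquad|a\alpha|^{-0.1}.\tag{36}$$

Each has grown by a factor of at least $1+\eta/20-O(\eta^2)$. By (34) and (35), the left sides exceed the old bounds by a factor of at most $1+C\eta^{3/2}$. This gives (22) with the stated margin.

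Condition (21) persists, because $b^{1/2}$ decreases by at least $\eta b^{1/2}/5$, while $\gamma$ changes by at most $C_\eta b$. ∎

## 6. Shooting

The constants $\eta$ and $\theta$ are now fixed. Say that $U$ *exits upward* at time $\tau$ if it is modulated on $[0,\tau]$, $\phi>-1$ on that interval, and $\phi(\tau)>1$. Define *downward exit* symmetrically. A solution cannot do both, and each property is stable under small $H^4$ perturbations of the data.

**Lemma 8.** *Let $U$ be modulated on $[0,\tau_0]$ and trapped at $\tau_0$. If $\tau_0>0$, assume also that $|\phi|<1$ on $[0,\tau_0]$. Then, by time $\tau_0+2|a/\alpha|(\tau_0)$, either $U$ exits or it blows up. In the second case, the solution (7) collapses.*

*Proof.* Apply Proposition 7 repeatedly, as long as $|\phi(\tau_n)|\le1$, to obtain times $\tau_0<\tau_1<\cdots$. At each step, each of $|a|$, $b$ and $|a/\alpha|$ is multiplied by a factor in $[1-2\eta,1-\eta/2]$. So all these times are at most $\tau_0+2|a/\alpha|(\tau_0)$.

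Suppose that $|\phi(\tau_n)|>\frac12$ for some $n$, and take the first such $n$. By (24), $\phi$ then keeps its sign, and $|\phi|$ increases by at least $\eta/4$ per step until it exceeds $1$. So $U$ exits.

Otherwise the iteration never stops, and $|\phi|<1$ throughout. Then $\tau_n\uparrow\tau_*$, with $\tau_*-\tau_n\asymp|a/\alpha|(\tau_n)$. Since $b$ decays geometrically, (23) gives

$$\big|\log|\alpha(\tau_n)/\alpha(\tau_0)|\big|\lesssim\log(n+2).$$

For large $n$ we have $n\asymp|\log(\tau_*-\tau_n)|$. Hence

$$\|U(\tau)\|_\infty^{-1}\asymp|a(\tau)|=(\tau_*-\tau)|\log(\tau_*-\tau)|^{O(1)}.$$

Summing (23) shows that $\gamma$ has a limit $\gamma_*$. It also shows that $g^\sharp$, and therefore $g$, converges in $\mathcal H$. Since $\overline{\Gamma_\gamma(r,-s)}=\Gamma_\gamma(r,s)$, formula (7) gives collapse for either sign of $\kappa$, with $c=1-\delta(1-\gamma_*)$. ∎

**Lemma 9.** *Fix $b>0$ sufficiently small, and let $k\ge4$. For all sufficiently small $\delta\neq0$ there is a path $U_0^\sigma$, $\sigma\in[-2,2]$, of radial $C_c^\infty$ data, continuous in $H^k$, with $\|U_0^\sigma\|_{H^k}\le C_k$. These data are trapped at $\tau=0$, with parameters that are continuous in $\sigma$ and satisfy*

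$$a=1+O(b^{3/2}),\qquad\alpha=-be^{i\sigma}+O(b^{3/2}).$$

*Proof.* Put $\alpha=-be^{i\sigma}$. By (10), the sequence

$$p_0=-2\sqrt\pi\operatorname{Im}\alpha,\qquad p_1=0,\qquad p_n=-2i\sqrt\pi\,\alpha\sum_{l=2}^n\frac1l\quad(n\ge2)$$

solves $Dp=iZ_+[\alpha]$ coefficientwise. Multiply $p_n$ by $\chi(b^{1.1}n)$, where $\chi$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Call the result $p$ again.

The truncation creates errors $O(b^{2.1}|\log b|)$ in $O(b^{-1.1})$ coefficients of $Dp$. So the function $h=-\frac12p_0e_0+m^{-1}Pp$ satisfies $\ell(h)=0$, $\mathcal Lh=Dp$, and

$$\|\mathcal Lh-iZ_+[\alpha]\|\lesssim b^{1.55}|\log b|,\qquad\|h\|\lesssim b^{0.45}|\log b|,\qquad\|h\|_X+\|Ah\|\lesssim b.$$

Here we used (10) for $\|h\|_X$, and $Ah=\mathcal Lh+\Pi V_{Q_+}h$ for $\|Ah\|$. By Lemma 3(a), $\|h\|_M\lesssim b^{0.72}$. Hence $\|V_hQ_++|h|^2h\|\lesssim b^{1.7}$.

Put $f=Q_++h$. Since $DQ_+=\Pi(|Q_+|^2Q_+)$ by (12), we get

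$$\|Df-\Pi(|f|^2f)-iZ_+[\alpha]\|\lesssim b^{1.54}.$$

Let $J=\mathbf 1_{[1/N,N]}(A)$, and set

$$U_0=Jf+A_\delta^{-1}J(1-\Pi)(|f|^2f).$$

Let $\delta\to0$, and then $N\to\infty$. Uniformly in $\sigma$, we have $\|U_0-f\|+\|A(U_0-f)\|\to0$. By Lemma 3(a), it follows that

$$A_\delta U_0-|U_0|^2U_0\to Df-\Pi(|f|^2f)\quad\text{in }\mathcal H.$$

Fix $N$ large. For all small $\delta$, the data $U_0$ are then bounded in $H^k$ independently of $\delta$ and $\sigma$, and

$$\|U_0-f\|+\|A(U_0-f)\|+\|U_\tau(0)-Z_+[\alpha]\|\lesssim b^{1.54}.$$

For each fixed $\delta$, approximate this path in $H^k$ by a piecewise linear path of radial $C_c^\infty$ functions, closely enough to keep these bounds.

For small $\delta$, conditions (20) now hold at the parameters $(1,0,\alpha,0)$ up to an error $O(b^{1.54})$. Their Jacobian is uniformly invertible, and their second derivatives in the parameters are bounded. The inverse function theorem gives an exact solution within distance $O(b^{1.54})$, continuous in $\sigma$. For these parameters,

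$$\mathcal N\lesssim b^{1.54},\qquad\|g\|_M\lesssim b^{0.72},\qquad\|g\|\le1.$$

So the data are trapped. ∎

**Proof of Theorem 1.** We may assume that $k\ge4$. In the family of Lemma 9, take $\phi(0)=\sigma+O(b^{1/2})$. The sets of $\sigma$ giving upward and downward exit are open and disjoint, and they contain $2$ and $-2$ respectively. Since $[-2,2]$ is connected, some $\sigma$ gives no exit.

By Lemma 8, that solution blows up at a time $\tau_*\le3/b$. The corresponding solution (7) has $\|u_0\|_{H^k}\le C_k|\delta|^{1/2}$ and collapses at $T_*\le3/(b|\delta|)$. Take $|\delta|=(\varepsilon/C_k)^2$. ∎

**Proof of Theorem 2.** We may assume that $1\le k<2$. It suffices to approximate a given radial $u_1\in C_c^\infty$.

Take the family of Lemma 9, bounded in $H^4$. Transfer it to (1) by (7), followed by the scaling $u\mapsto\rho\,u(\rho^2t,\rho^2y)$, with $|\delta|=\rho^{-k}$. The resulting data are $O(\rho^{k/2-1})$ in $H^k$. The times $\tau\le4/b$ correspond to times $t\le4\rho^{k-2}/b$.

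Fix $\rho$ so large that these data are as small as we wish, and that $4\rho^{k-2}/b$ is less than both $\varepsilon$ and the lifespan of $u_1$. Under the same change of variables, $u_1$ gives a solution $\Psi$ of (6) on $[0,4/b]$.

Put $\Psi_n(\tau,r,s)=\Psi(\tau,r,s-n)$, and let $U^{\sigma,n}$ be the solution with data $U_0^\sigma+\Psi_n(0)$. After a translation, these data correspond to $u_1$ plus a small $C_c^\infty$ function. So it suffices to show that some $U^{\sigma,n}$ blows up as in Lemma 8 by time $4/b$.

We first record a stability statement. Suppose that $\sigma_n\to\sigma$, and that $U^\sigma$ is modulated on $[0,\bar\tau]\subset[0,4/b]$. Cubic terms containing both $U^\sigma$ and $\Psi_n$ tend to $0$ in $H^4$, uniformly in time. So Gronwall's lemma gives

$$U^{\sigma_n,n}-U^\sigma-\Psi_n\to0\quad\text{in }C([0,\bar\tau];H^4)\cap C^1([0,\bar\tau];H^2).$$

Also $\Psi_n$, $\partial_\tau\Psi_n$ and $\partial_s\Psi_n$ tend weakly to $0$ in $\mathcal H$, uniformly in time. So the equations (20) converge, together with their derivatives in the parameters. Hence $U^{\sigma_n,n}$ is modulated on $[0,\bar\tau]$ for large $n$, and its parameters converge uniformly to those of $U^\sigma$.

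In particular, for large $n$ the initial parameters of $U^{\sigma,n}$ are defined for all $\sigma$ and are continuous in $\sigma$. The endpoints $\sigma=\pm2$ exit in opposite directions. Choose $\sigma_n$ that gives no exit, and pass to a subsequence with $\sigma_n\to\sigma$.

By stability, $U^\sigma$ does not exit by time $4/b$. So it blows up by time $3/b$, through trapped times $\tau_N$ as in the proof of Lemma 8.

At these times $U^\sigma$ satisfies (22) with the fixed margin $1-\eta/40$. The bounds (36) tend to infinity as $N\to\infty$. On the other hand, $\Psi_n$ contributes to $\mathcal N$, $\|g\|_M$ and $\|g\|$ an amount bounded independently of $n$ and $N$.

Fix $N$ large, and then take $n$ large. Then $U^{\sigma_n,n}$ is trapped at $\tau_N$, has $|\phi|<1$ on $[0,\tau_N]$, and satisfies $2|a/\alpha|(\tau_N)\le1/b$. Since it does not exit, Lemma 8 gives collapse by time $4/b$. ∎
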